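# Linear lattices do not form a variety and are not closed under duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** A lattice is *linear*, or of type 1, if it is isomorphic to a lattice of commuting equivalence relations. Over every field we construct a lattice of subspaces of a finite-dimensional vector space that has a non-linear homomorphic image. Hence linear lattices cannot be characterised by identities. The same follows for the lattices embeddable in lattices of normal subgroups, of ideals, or of submodules over any fixed nonzero ring. Over a finite field of characteristic 2, the dual of our non-linear lattice is linear. Hence the class of linear lattices is not self-dual.

## 1. Introduction

A *representation* of a lattice $L$ on a set $Y$ assigns to each $a\in L$ an equivalence relation $\rho(a)$ on $Y$ such that
$$\rho(a\wedge b)=\rho(a)\cap\rho(b),\qquad \rho(a\vee b)=\rho(a)\circ\rho(b).$$
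The lattice is *linear* if it has an injective representation. Lattices of normal subgroups and of submodules are linear. We write $\operatorname{Sub}(V)$ for the lattice of subspaces of a vector space $V$.

### Previous results

Jónsson [J1] showed that the lattices with representations of type 3 and type 2 are, respectively, all lattices and all modular lattices. Both classes are self-dual varieties. He also showed that linear lattices are Arguesian [J1], that they are axiomatised by quasi-identities [J2], and that the Arguesian law is self-dual [J3].

Haiman [H1, §3.0] lists four fundamental questions about the class of linear lattices. The first two are:

1. Is it a variety? Equivalently, is it closed under homomorphic images?
2. Is it self-dual?

He calls the first "the most important open question concerning linear lattices". See also the survey [W].

Haiman [H2] later constructed non-linear Arguesian lattices and proved that linearity has no finite axiomatisation. His examples violate identities valid in all linear lattices, so they are not homomorphic images of linear lattices. Andréka and Bredikhin [AB] answered the analogue of question 1 negatively for algebras of arbitrary binary relations under composition, converse, intersection and identity.

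In 2025 Herrmann [He3, §1] listed question 1 as open, along with its versions for normal subgroups, ideals and submodules. He also asked whether every homomorphic image of a lattice of subspaces of a finite vector space is linear.

### New results

We answer all these questions negatively.

**Theorem 1.** For every field $F$ there are a finite-dimensional $F$-vector space $V$ and a sublattice $L$ of $\operatorname{Sub}(V)$ with a homomorphic image $\bar L$ that is not linear.

**Theorem 2.** If $F$ is finite of characteristic 2, then $\bar L$ can be chosen so that its dual has an injective representation on a finite set. In particular, there is a finite linear lattice whose dual is not linear.

**Corollary 3.** None of the following classes is closed under homomorphic images:

- the linear lattices;
- the lattices embeddable in normal subgroup lattices of groups;
- the lattices embeddable in ideal lattices of rings;
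- for any fixed nonzero unital ring $R$, the lattices embeddable in submodule lattices of $R$-modules.

*Proof.* Each class consists of linear lattices and contains the lattice $L$ of Theorem 1 for a suitable $F$. For ideals, use the ring $F\oplus V$ with $V^2=0$. For modules, take a simple $R$-module $S$, let $F$ be the prime field of $\operatorname{End}_R(S)$, and use the embedding $U\mapsto S\otimes_FU$. ∎

### Method

Our construction can be compared with the characterisation of quantaloids of closed cribles by Heymans and Stubbe [HS]. Their key idea is to recover the *maps* from an abstract calculus of relations, and then to describe relations by *spans of maps*. This exhibits the calculus as a Grothendieck localisation of a free one. In their setting quotients preserve representability, since a quotient by a locally left exact nucleus just enlarges the topology.

A lattice congruence has to respect only the relations defined by lattice terms, whereas a topology has to respect all spans. Our lattice has two intervals that a span of maps ties together in every representation, although a lattice congruence can collapse one without the other. Section 2 constructs coordinate maps. Sections 3–5 build the lattice, and Section 6 builds the span. Section 7 proves Theorem 2. These sections work directly with sets. Section 8 returns to quantaloids.

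The lattice is assembled from intervals in the manner of Herrmann's glued sums [He1]. Lemma 4 is a coordinatisation result of a known kind (compare [He2]), proved here in the form we need. The characteristic 2 computation is a version of the Mermin–Peres magic square [M], placed on a subdivided $K_{3,3}$ as in [A].

## 2. Recovering maps from relations

All vector spaces are over a field $k$.

**Lemma 4.** Let $6\le\dim W<\infty$. Let $\rho$ be a representation of $\operatorname{Sub}(W)$ on a nonempty set $Y$, with $\rho(0)$ equality and $\rho(W)=Y^2$. Then there are a vector space $M$ and a bijection $Y\to W\otimes M$ that carries each $\rho(U)$ to congruence modulo $U\otimes M$.

*Proof.* Write $\sim_U$ for $\rho(U)$. Fix $o\in Y$ and let $O_U$ be its $\sim_U$-class. When $U=kw$, write $\sim_w$ and $O_w$.

*Step 1: the set $M$.* Let $w,w'$ be independent. For $y\in O_w$ there is a unique $p_{ww'}(y)\in O_{w'}$ with $y\sim_{w-w'}p_{ww'}(y)$, because $kw\le kw'\oplus k(w-w')$. The maps $p_{ww'}$ and $p_{w'w}$ are mutually inverse. For independent $w,w',w''$ we have
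$$p_{w'w''}\,p_{ww'}=p_{ww''},\tag{1}$$
because $\langle w,w''\rangle\cap\langle w-w',w'-w''\rangle=k(w-w'')$.

For arbitrary nonzero $w,w'$, put $p_{ww'}=p_{zw'}p_{wz}$, where $z\notin\langle w,w'\rangle$. By (1) this extends the earlier definition, and it is unchanged if $z$ is replaced by a vector outside $\langle w,w',z\rangle$. So it does not depend on $z$. Using a single $z$, we get (1) for all nonzero $w,w',w''$.

Hence there are a set $M$ and bijections $M\to O_w$, $m\mapsto wm$, with $p_{ww'}(wm)=w'm$. There is an element $0\in M$ with $w0=o$ for all $w\neq 0$.

*Step 2: coordinate maps.* Let $0\ne\xi\in W^*$ and $\xi(w)=1$. Each $\sim_{\ker\xi}$-class meets $O_w$ exactly once. Define $\kappa_\xi:Y\to M$ by
$$y\sim_{\ker\xi}w\,\kappa_\xi(y).$$
Two different choices of $w$ are independent and have their difference in $\ker\xi$, so they give the same map. Put $\kappa_0=0$. These maps have three properties.

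(a) The nonempty fibres of $\kappa_\xi$ are the $\sim_{\ker\xi}$-classes, and $\kappa_\xi(o)=0$.

(b) The restriction of $\kappa_\xi$ to $O_U$ depends only on $\xi|_U$. Indeed, it is zero if $\xi|_U=0$. Otherwise choose $w\in U$; then $\kappa_\xi(y)$ is the unique $m$ with $y\sim_{U\cap\ker\xi}wm$.

(c) If $\xi_i(w_j)=\delta_{ij}$ for $1\le i,j\le r$, then $(\kappa_{\xi_1},\dots,\kappa_{\xi_r})$ maps $O_{\langle w_1,\dots,w_r\rangle}$ onto $M^r$. Indeed, a $\sim_{w_i}$-step can give the $i$-th coordinate any value, and it leaves the others fixed.

*Step 3: operations.* For independent $\xi,\eta$, properties (a) and (c) give a unique binary operation $+$ on $M$ with
$$\kappa_{\xi+\eta}=\kappa_\xi+\kappa_\eta.\tag{2}$$
If $\xi,\eta,\xi',\eta'$ are independent, some pair $w_1,w_2$ is dual to both $(\xi,\eta)$ and $(\xi',\eta')$. By (b) and (c), the two pairs then give the same operation. As $\dim W\ge6$, any two pairs can be compared in this way with a third. So $+$ does not depend on the pair.

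Likewise each $\lambda\in k$ gives a unary operation with $\kappa_{\lambda\xi}=\lambda\kappa_\xi$ for all $\xi\ne0$. Evaluation at $o$ gives $\lambda0=0$, so this formula also holds for $\xi=0$.

Evaluating (2) on $O_{w_1}$ and $O_{w_2}$ gives $m+0=m=0+m$. So (2) also holds when $\xi$ or $\eta$ is zero. Now let $\xi,\eta\in k\xi_0$ with $\xi_0\neq0$, and take $\zeta\notin k\xi_0$. Then
$$\kappa_\zeta+\kappa_{\xi+\eta}=\kappa_{\zeta+\xi+\eta}=(\kappa_\zeta+\kappa_\xi)+\kappa_\eta.$$
Each $\sim_{\ker\xi_0}$-class contains a point where $\kappa_\zeta=0$. Thus (2) holds for all $\xi,\eta$.

For each $y$, the map $\xi\mapsto\kappa_\xi(y)$ therefore preserves all the operations. By (c), any three elements of $M$ lie in the image of one such map, so $M$ is a vector space. We obtain a map $Y\to\operatorname{Hom}(W^*,M)=W\otimes M$, which is onto by (c). By (a), $y\sim_Uy'$ holds exactly when the images of $y$ and $y'$ agree on $U^\perp$. The case $U=0$ gives injectivity. ∎

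**Lemma 5.** Let $h:W\to W'$ be a linear map of rank at least 2 between finite-dimensional spaces. Let $\Psi:W\otimes M\to W'\otimes M'$ be a function such that, for every $U\le W$,
$$y-y'\in U\otimes M\ \Longrightarrow\ \Psi(y)-\Psi(y')\in h(U)\otimes M'.$$
Then $\Psi=h\otimes g+\Psi(0)$ for a unique linear map $g:M\to M'$.

*Proof.* We may assume $\Psi(0)=0$. The cases $U=\ker h$ and $U=W$ reduce the problem to $h=\mathrm{id}_{k^n}$ with $n\ge2$. The coordinate hyperplanes give $\Psi(m_1,\dots,m_n)=(g_1(m_1),\dots,g_n(m_n))$. For $i\ne j$, the subspace $k(e_i+\lambda e_j)$ gives
$$g_j(m'+\lambda m)-g_j(m')=\lambda g_i(m).$$
So all the $g_i$ are equal and linear. ∎

## 3. A square complex

Let $\Gamma$ be the point–line incidence graph of the projective plane of order 3. It is connected, bipartite and 4-regular, with 26 vertices, 52 edges and no 4-cycles.

Let $K=\Gamma\times\Gamma$ be the product cell complex. Its sets of vertices, edges and squares have sizes
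$$|K_0|=676,\qquad |K_1|=|K_2|=2704.$$
Orient $\Gamma$ and give $K$ the product orientation. Chains and cochains have coefficients in $k$. For an edge $e$ and a square $f$, write
$$\partial f=\sum_e[f:e]\,e,\qquad \delta e=\sum_f[f:e]\,f.$$
The *star* of $e$ is the set of four squares containing it. Two distinct squares share at most one edge. We have $H^2(K)=H^1(\Gamma)\otimes H^1(\Gamma)$, of dimension $27^2=729$.

**Lemma 6.**

(i) Let $Z\subseteq K_1$ be a union of two sets, each of which is the boundary of a square or has at most two elements. Every 1-cycle supported on $Z$ is a linear combination of boundaries $\partial f$ supported on $Z$.

(ii) Let $Z\subseteq K_2$ be a union of two sets, each of which is a star or has at most two elements. Every 2-coboundary supported on $Z$ is a linear combination of coboundaries $\delta e$ supported on $Z$.

*Proof.* (i) The 1-skeleton of $K$ is a simple bipartite graph whose 4-cycles are exactly the square boundaries. This settles the case $|Z|\le4$.

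Two distinct squares are disjoint or meet in one vertex or one edge. So the cycle space of their union is spanned by their boundaries.

Finally, let $Z$ consist of a square boundary and at most two further edges. Any other circuit in $Z$ contains a path of these further edges that joins two vertices of the square and has no inner vertex on it. Close this path by a path of length at most two in the square. The result is a circuit of length at most four. It must be a second square sharing two edges with the first, which is impossible.

(ii) *Cuts in $\Gamma$.* We claim that more than four edges leave any vertex set $S$ with $2\le|S|\le24$. By symmetry assume $s=|S|\le13$. Suppose $S$ induces $q$ edges, with degrees $d_a$. Two vertices are joined by at most one path of length at most two. Hence $\sum d_a^2\le s(s-1)$, and so $4q^2\le s^2(s-1)$. If $4s-2q\le4$, this gives $16(s-1)\le s^2$, which is false for $2\le s\le13$.

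*The analogue of (ii) for $\Gamma$.* Let $Z$ be a union of two edge sets of $\Gamma$, each a vertex star $\operatorname{st}(a)$ or of size at most two. We show that a coboundary $\delta g$ supported on $Z$ is a combination of vertex coboundaries supported on $Z$. The function $g$ is constant on the components of $\Gamma-Z$.

If $|Z|\le4$, each component has 1, 25 or 26 vertices, and not all are singletons. So $g$ is constant away from at most one vertex, whose star is $Z$.

Otherwise $Z$ consists of the stars of $r\in\{1,2\}$ vertices and at most $4-2r$ further edges. Delete these vertices and edges. Suppose the remainder splits into two nonempty parts with no edge between them. The numbers of edges of $\Gamma$ leaving the two parts then have sum at most $4r+2(4-2r)=8$. But each number is at least four, and that of the larger part exceeds four. So the remainder is connected, and $g$ is constant away from the $r$ vertices. This proves the analogue.

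Write $[i]\in H^1(\Gamma)$ for the class of an edge $i$. The analogue has two consequences:

- the classes of any three distinct edges are independent;
- $[i]$ lies in the span of the classes of $\operatorname{st}(a)$ only if $i\in\operatorname{st}(a)$.

*The product.* The square $i\times j$ has class $[i]\otimes[j]$. Say that it lies in row $i$ and column $j$. Each star is a row star $\{i\}\times\operatorname{st}(b)$ or a column star $\operatorname{st}(a)\times\{j\}$.

If $Z$ meets at most three rows, a linear relation among its classes splits into one relation for each row, and the analogue for $\Gamma$ applies to each. The same holds for columns. Two cases remain.

In the first, $Z$ consists of four squares in distinct rows and distinct columns. Suppose $\sum_{r=1}^4 \lambda_r[i_r]\otimes[j_r]=0$. Apply to the first factor a functional that is 1 on $[i_1]$ and 0 on $[i_2],[i_3]$. Since $[j_1],[j_4]$ are independent, $\lambda_1=0$. By symmetry all $\lambda_r$ vanish.

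In the second, $Z=(\{i\}\times\operatorname{st}(b))\cup(\operatorname{st}(a)\times\{j\})$. Split the coboundary as $c_1+c_2$, with summands supported on the two stars. Their classes have the forms $[i]\otimes y$ and $x\otimes[j]$, and they sum to zero. If they are nonzero, then $x$ and $y$ are nonzero multiples of $[i]$ and $[j]$. In that event $i\times j$ lies in both stars, and moving a multiple of it from $c_1$ to $c_2$ makes both classes zero. Thus we may assume that $c_1$ and $c_2$ are coboundaries, each supported on one star. This case has already been treated. ∎

## 4. A plane configuration

Put $D=k^3$. Its subspaces of dimensions 1 and 2 are called *points* and *lines*.

**Lemma 7.** If $|k|$ exceeds an absolute constant, there are points $A_e$ ($e\in K_1$) and lines $G_f$ ($f\in K_2$) such that:

(i) $A_e\le G_f$ whenever $e$ is an edge of $f$;

(ii) the points of three distinct edges not in a common square span $D$;

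(iii) the lines of three distinct squares with no common edge have intersection zero.

*Proof.* Let $\Omega$ be the disjoint union of two copies of the vertex set of $\Gamma$. The *support* of a product cell consists of the vertices of its two factors, in the respective copies. Edges have supports of size three and squares have supports of size four. The three-element subsets of the support of a square are the supports of its edges.

Choose distinct scalars $z_\omega$ ($\omega\in\Omega$) and put
$$W=\Big\{w\in k^\Omega:\ \sum w_\omega=\sum z_\omega w_\omega=0\Big\}.$$
The vectors of $W$ supported in a given set of size $s\ge2$ form a space of dimension $s-2$. So the supports of edges and squares define pairwise distinct subspaces $\tilde A_e$ and $\tilde G_f$, of dimensions 1 and 2. They satisfy (i). They also satisfy (iii), since the three supports there have at most two common elements.

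Suppose three distinct spaces $\tilde A_e$ are dependent. Every element in the union of their supports then lies in at least two of the supports. So the union has exactly four elements. If three of these were in one copy of the vertex set, $\Gamma$ would contain a triangle. So there are two in each copy, and the three edges lie in a square.

Now take a linear map $\mu:W\to D$, and put $A_e=\mu\tilde A_e$ and $G_f=\mu\tilde G_f$. By the preceding paragraph, each instance of (ii) asks for the nonvanishing of a nonzero cubic polynomial in the entries of $\mu$.

For an instance of (iii), let $g_r,g_r'$ be a basis of $\tilde G_r$ for $r=1,2,3$. We need
$$\det(\mu g_1\times\mu g_1',\ \mu g_2\times\mu g_2',\ \mu g_3\times\mu g_3')\ne0.$$
To see that this polynomial is nonzero, work over the algebraic closure and choose generic functionals $\xi_r\in\tilde G_r^\perp$. The restrictions of $\xi_2$ and $\xi_3$ to $\tilde G_1$ range over the annihilators of $\tilde G_1\cap\tilde G_2$ and $\tilde G_1\cap\tilde G_3$. These annihilators are nonzero and together span $\tilde G_1^*$. So the restrictions are generically independent. The same holds for the other indices. Thus $\mu=(\xi_1,\xi_2,\xi_3)$ maps the three spaces onto the three coordinate planes.

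The product of all these polynomials is nonzero, and its degree does not depend on $k$. It has a nonzero value as soon as $|k|$ exceeds that degree. Every edge and every square occurs in one of the triples considered, so the images have the required dimensions. ∎

Fix such a field and configuration. For $l\le D$ put
$$I(l)=\{e:A_e\le l\},\qquad J(l)=\{f:l\le G_f\}.$$
Lemma 7 has the following immediate consequences.

- The $A_e$ are pairwise distinct, and so are the $G_f$.
- $I(G_f)$ is the boundary of $f$. For every other $l\ne D$ we have $|I(l)|\le2$.
- $J(A_e)$ is the star of $e$. For every other $l\ne0$ we have $|J(l)|\le2$.

Families indexed by cells will be extended linearly to chains and cochains.

**Lemma 8.** There are vectors $\alpha_e\in D$ and functionals $\beta_f\in D^*$ with
$$\alpha(\partial f)\in G_f,\qquad \beta(\delta e)\in A_e^\perp,\qquad \sum_{e,f}[f:e]\,\beta_f(\alpha_e)=1.\tag{3}$$

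*Proof.* The cochains $\alpha\in D^{K_1}$ satisfying the first condition form a space of dimension at least $3\cdot2704-2704=5408$.

Since $|K_1|=|K_2|$, the cocycle space $Z^1(K;k)$ has the same dimension as $H^2(K)$, namely 729. So $Z^1(K;D)+\prod_eA_e$ has dimension at most $3\cdot729+2704=4891$.

Choose $\alpha$ in the first space but not in the second. Then $\delta\alpha\notin\delta(\prod_eA_e)$. Let $(\beta_f)$ be a functional on $D^{K_2}$ that vanishes on $\delta(\prod_eA_e)$ and equals 1 on $\delta\alpha$. ∎

## 5. The lattice and its quotient

Let $T$ be the space of 0-boundaries of $K$, spanned by the vectors $u_e=\partial e$. Let $\Phi=H^2(K)$, spanned by the classes $\phi_f$ of the squares. Thus
$$\sum_e[f:e]\,u_e=0,\qquad \sum_f[f:e]\,\phi_f=0.\tag{4}$$
Put $B=\Phi^*$, $N=k^6$ and
$$V=B\oplus D\oplus T\oplus N,\qquad \dim V=729+3+675+6=1413.$$
For $l\le D$ define
$$
\begin{aligned}
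T(l)&=\langle u_e:e\in I(l)\rangle, & P(l)&=l+\langle\alpha_e+u_e:e\in I(l)\rangle\ \le D\oplus T,\\
\Phi(l)&=\langle\phi_f:f\in J(l)\rangle, & E(l)&=l^\perp+\langle\beta_f+\phi_f:f\in J(l)\rangle\ \le D^*\oplus\Phi.
\end{aligned}
$$

**Lemma 9.** For all $l,l'\le D$:

(a) $P(l)\cap D=l$, $\ P(l)\cap P(l')=P(l\cap l')$, and $T(l)\cap T(l')=T(l\cap l')$;

(b) $E(l)\cap D^*=l^\perp$, $\ E(l)\cap E(l')=E(l+l')$, and $\Phi(l)\cap\Phi(l')=\Phi(l+l')$.

*Proof.* (a) We may assume $l,l'\ne D$. If the boundary of $f$ lies in $I(l)\cup I(l')$, then two of its edges lie in one of these sets, so $G_f$ equals $l$ or $l'$. By Lemma 6(i) and (3), every cycle supported on $I(l)\cup I(l')$ can therefore be written as $z-z'$. Here $z,z'$ are cycles supported on $I(l),I(l')$ respectively, with $\alpha(z)\in l$ and $\alpha(z')\in l'$. The case $l=l'$ gives $P(l)\cap D=l$.

An element of $P(l)\cap P(l')$ has the form
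$$x=d+\alpha(c)+\partial c=d'+\alpha(c')+\partial c',$$
where $d\in l$, $d'\in l'$, and the chains $c,c'$ are supported on $I(l),I(l')$. Write the cycle $c-c'$ as $z-z'$. Then $c''=c-z=c'-z'$ is supported on $I(l)\cap I(l')=I(l\cap l')$. Moreover $d''=d+\alpha(z)=d'+\alpha(z')$ lies in $l\cap l'$. Hence
$$x=d''+\alpha(c'')+\partial c''\in P(l\cap l').$$
The reverse inclusion is clear. Omitting the $D$-components proves the statement about $T$.

(b) Apply the same argument in $D^*$, with points $G_f^\perp$ and lines $A_e^\perp$. Use $\beta$, $\phi_f$ and Lemma 6(ii) in place of $\alpha$, $u_e$ and Lemma 6(i). ∎

Identify $D^*\oplus\Phi$ with $(B\oplus D)^*$, and define
$$\sigma(l)=E(l)^\perp\le B\oplus D,\qquad \pi(l)=B\oplus P(l)\oplus N.$$
By Lemma 9, $\sigma$ preserves sums, $\pi$ preserves intersections, and
$$\sigma(l)+B=B+l=\pi(l)\cap(B+D).\tag{5}$$
In particular $\sigma(l)\le\pi(l)$. We also have $\sigma(0)=0$, $\pi(0)=B+N$, $\sigma(D)=B+D$ and $\pi(D)=V$. Define
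$$L=\{X\le V:\ \sigma(l)\le X\le\pi(l)\text{ for some }l\le D\}.$$

By (5), the subspace $l$ is determined by $X$: it is the projection of $X\cap(B+D)$ to $D$. Call it the *level* of $X$. If $X,X'$ have levels $l,l'$, then $X+X'$ has level $l+l'$ and $X\cap X'$ has level $l\cap l'$. So $L$ is a sublattice of $\operatorname{Sub}(V)$.

Let $\bar X$ be the projection of $X$ to $T\oplus N$. For $X$ of level $l$, put
$$r(X)=\dim X-\dim l=\dim(X\cap B)+\dim\bar X.\tag{6}$$
The first expression shows that $r(X)+r(X')=r(X+X')+r(X\cap X')$. The second shows that $r$ is order-preserving. For any order-preserving valuation on a lattice, the relation
$$X\mathrel\theta X'\iff r(X+X')=r(X\cap X')$$
is a congruence [B, Ch. X]. Put $\bar L=L/\theta$.

The subspaces $B$, $B+D$ and $V$ belong to $L$, and $r(B)=r(B+D)<r(V)$. Thus $\theta$ identifies $B$ with $B+D$, but does not identify $B+D$ with $V$.

## 6. The quotient is not linear

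**Proposition 10.** Every representation $\rho$ of $L$ with $\rho(B)=\rho(B+D)$ satisfies $\rho(B+D)=\rho(V)$.

*Proof.* Suppose not. Restricting to a suitable class $Y$ of $\rho(V)$, we may assume that $\rho(B+D)\ne\rho(V)=Y^2$.

*Step 1: compatible difference maps.* Put $H_l=\pi(l)/\sigma(l)$. For $l\le l'$, let $h_{ll'}:H_l\to H_{l'}$ be induced by inclusion. Every $H_l$ contains a copy of $N$, on which these maps are injective. So all the dimensions and ranks are at least six.

Let $Q$ be a class of $\rho(\pi(l))$. The interval $[\sigma(l),\pi(l)]\cong\operatorname{Sub}(H_l)$ is represented on $Q/\rho(\sigma(l))$. Lemma 4 gives a surjective coordinate map
$$c_{l,Q}:Q\to H_l\otimes M_{l,Q}.$$

Let $l\le l'$, and let $Q'$ be the class of $\rho(\pi(l'))$ containing $Q$. Since $\sigma(l)\le\sigma(l')$, there is a function $\Psi$ with $\Psi c_{l,Q}=c_{l',Q'}|_Q$. It satisfies the hypothesis of Lemma 5 for $h_{ll'}$, because $\rho(X)\subseteq\rho(X+\sigma(l'))$. So, up to a constant, $\Psi=h_{ll'}\otimes g$ for a unique linear map $g:M_{l,Q}\to M_{l',Q'}$. By uniqueness, these maps $g$ compose along chains $l\le l'\le l''$.

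For $l=D$ there is only one class. Write its coordinate map as
$$c:Y\to(T\oplus N)\otimes M,$$
and write $g_{l,Q}:M_{l,Q}\to M$ for the map associated with $l\le D$. Since $\rho(B+D)\ne Y^2$, we have $M\ne0$. Choose $m_0\in M$ and $\varepsilon\in M^*$ with $\varepsilon(m_0)=1$. For $x,y\in Q$ define
$$d_l(x,y)=(1\otimes\varepsilon g_{l,Q})\big(c_{l,Q}(y)-c_{l,Q}(x)\big)\in H_l.$$
For $x,y,z$ in one class of $\rho(\pi(l))$, and for $l\le l'$, we obtain
$$d_l(x,y)+d_l(y,z)=d_l(x,z),\qquad d_{l'}(x,y)=h_{ll'}\,d_l(x,y).\tag{7}$$

*Step 2: a configuration of shape $K$.* Fix $v_0\in K_0$. Since $K$ is connected, $v-v_0\in T$ for every vertex $v$. Choose $x_v\in Y$ with $c(x_v)=(v-v_0)\otimes m_0$.

Let the edge $e$ run from $v$ to $v'$. Then $c(x_{v'})-c(x_v)=u_e\otimes m_0$. Since $u_e\in\pi(A_e)+(B+D)$, the pair $(x_v,x_{v'})$ belongs to
$$\rho(\pi(A_e))\circ\rho(B+D)=\rho(\pi(A_e))\circ\rho(B)=\rho(\pi(A_e)).\tag{8}$$
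So $d_{A_e}(x_v,x_{v'})$ is defined, and by (7) its image in $H_D$ is $u_e$. By (5) it has a representative
$$s_e=b_e+a_e+\alpha_e+u_e\in\pi(A_e),\qquad b_e\in B,\quad a_e\in A_e.$$

*Step 3: the contradiction.* The four points $x_v$ of a square $f$ lie in one class of $\rho(\pi(G_f))$. Applying (7) around the square gives
$$\sum_e[f:e]\,s_e\in\sigma(G_f).$$
The terms $u_e$ cancel by (4). The functional $\beta_f+\phi_f$ vanishes on $\sigma(G_f)$, so
$$\sum_e[f:e]\big(\phi_f(b_e)+\beta_f(a_e)+\beta_f(\alpha_e)\big)=0.$$
Sum over all $f$. The first terms sum to 0 by (4). By (3), the second terms sum to 0 and the third terms sum to 1. Thus $1=0$, a contradiction. ∎

The span described in the introduction appears in (8). Its apex consists of the families $(x_v)$, together with intermediate points witnessing the first composite there. One leg reads $m_0$ in the interval $[B+D,V]$. The other reads the intermediate points in the interval $[B,B+D]$.

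**Proof of Theorem 1.** Take $k=F$ if $F$ is infinite, and otherwise take a sufficiently large finite extension of $F$. Then $V$ is finite-dimensional over $F$, and $L$ is a lattice of $F$-subspaces. An injective representation of $\bar L$ would give a representation of $L$ with $\rho(B)=\rho(B+D)\ne\rho(V)$. Proposition 10 excludes this. ∎

## 7. In characteristic 2 the dual is linear

In this section $k$ is a finite field of characteristic 2, large enough for Lemma 7. Square roots in $k$ exist uniquely and are additive.

**Lemma 11.** For every $\gamma\in k^{K_2}$ there are functions $g_e:\Phi\to k$ ($e\in K_1$) such that
$$\sum_e[f:e]\big(g_e(t+\lambda\phi_f)-g_e(t)\big)=\lambda\gamma_f\tag{9}$$
for all $f\in K_2$, $t\in\Phi$ and $\lambda\in k$.

*Proof.* The vectors $\gamma$ for which (9) is solvable form a subspace of $k^{K_2}$.

Linear functions $g_e$ give $\gamma_f=\sum_e[f:e]g_e(\phi_f)$. A vector $z$ orthogonal to all these $\gamma$ satisfies $\sum_f[f:e]z_f\phi_f=0$ for every $e$. By Lemma 6(ii), $z$ is constant on each star. Since $\Gamma$ is connected, $z$ is then constant on each row and each column, and hence constant. So (9) is solvable whenever $\sum_f\gamma_f=0$. It remains to solve it for one $\gamma$ with $\sum_f\gamma_f=1$.

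Take two lines of the projective plane of order 3. Let $p_1,p_2,p_3$ and $p_1',p_2',p_3'$ be their points other than the intersection point. The nine lines $p_rp_s'$ are distinct. They give nine edge-disjoint paths of length two in $\Gamma$, one from each $p_r$ to each $p_s'$.

Put $w_1=(1,0)^{\mathsf T}$, $w_2=(0,1)^{\mathsf T}$ and $w_3=(1,1)^{\mathsf T}$. Label both edges $j$ of the path from $p_r$ to $p_s'$ by the matrix $n_j=w_rw_s^{\mathsf T}$. Put $n_j=0$ on all other edges. The labels at each vertex sum to zero, so $[j]\mapsto n_j$ defines a linear map $H^1(\Gamma)\to\mathrm{Mat}_2(k)$. Fix an edge $i_0$ of $\Gamma$. Since $[i_0]\ne0$, there is a linear map
$$R:\Phi\to\mathrm{Mat}_2(k)\quad\text{with}\quad R(\phi_{i_0\times j})=n_j\ \text{ for all }j.$$

Consider the bilinear form $\omega(x,y)=x_{11}y_{22}+x_{12}y_{21}$. It satisfies $\omega(x,x)=\det x$. For a vertex $b$ of $\Gamma$, let $S_b$ be the span of the labels at $b$. It consists of singular matrices, so $\omega$ is alternating on $S_b$. Choose a complement of $S_b$. For $u,u'\in S_b$ and $x,x'$ in the complement, the formula
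$$(u+x,\ u'+x')\mapsto\omega(u,u')+\omega(u,x')+\omega(u',x)$$
defines an alternating form on $\mathrm{Mat}_2(k)$. It is the polar form of a quadratic form $q_b$. Thus
$$q_b(x+u)=q_b(x)+q_b(u)+\omega(u,x)\qquad(u\in S_b,\ x\in\mathrm{Mat}_2(k)).\tag{10}$$

Put $g_{i_0\times b}=\sqrt{q_b\circ R}$, and put $g_e=0$ on all other edges of $K$. For squares outside row $i_0$, equation (9) holds with $\gamma_f=0$. Let $f=i_0\times j$, where $j$ has ends $b,b'$. The two $\omega$-terms supplied by (10) cancel, so (9) holds with
$$\gamma_f=\sqrt{q_b(n_j)+q_{b'}(n_j)}.$$
Therefore
$$\Big(\sum_f\gamma_f\Big)^2=\sum_b\ \sum_{j\in\operatorname{st}(b)}q_b(n_j).$$
Only the six vertices $p_r,p_s'$ can contribute. By (10), the contribution of $p_r$ is $\omega(w_rw_1^{\mathsf T},w_rw_2^{\mathsf T})$, which equals $0,0,1$ for $r=1,2,3$. The contribution of $p_s'$ is $\omega(w_1w_s^{\mathsf T},w_2w_s^{\mathsf T})=0$. The total is 1. ∎

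**Proof of Theorem 2.** Fix a solution of (9) for $\gamma_f=\beta_f(\alpha(\partial f))$. We construct a representation of the dual of $L$ whose kernel is $\theta$.

*Step 1: difference maps.* Let $t,t'\in\Phi=B^*$ with $t'-t\in\Phi(l)$. We claim that there is a unique functional $s_l(t,t')$ on $\pi(l)$ that

- vanishes on $\sigma(l)+N$,
- equals $t'-t$ on $B$, and
- takes the value $g_e(t')-g_e(t)$ at $\alpha_e+u_e$ for each $e\in I(l)$.

Uniqueness holds because these subspaces and vectors span $\pi(l)$.

For existence, lift $t'-t$ to an element of $E(l)$ and restrict it to $B+l=B+\sigma(l)$. If $l$ is neither $D$ nor one of the $G_f$, the vectors $u_e$ ($e\in I(l)$) are independent, so this functional extends as required. If $l=D$, then $t=t'$ and the zero functional works. If $l=G_f$, then $t'-t=\lambda\phi_f$, and the functional on $B+l$ is $\lambda(\beta_f+\phi_f)$. The only relation to check is
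$$\sum_e[f:e](\alpha_e+u_e)=\alpha(\partial f),$$
and the prescribed values respect it by (9). This proves the claim.

Put $Y=\Phi\times(T\oplus N)^*$. Regard the second factor as the functionals on $V$ that vanish on $B+D$. For $y=(t,\tau)$ and $y'=(t',\tau')$ with $t'-t\in\Phi(l)$, define
$$d_l(y,y')=s_l(t,t')+(\tau'-\tau)|_{\pi(l)}.$$
By the uniqueness of $s_l$, whenever the left sides are defined we have
$$d_l(y,y')+d_l(y',y'')=d_l(y,y''),\qquad d_{l'}(y,y')|_{\pi(l)}=d_l(y,y')\quad(l\le l').\tag{11}$$
For $X\in L$ of level $l$, define
$$\rho(X)=\{(y,y'):\ t'-t\in\Phi(l)\ \text{ and }\ d_l(y,y')|_X=0\}.$$
By (11), this is an equivalence relation.

*Step 2: the lattice operations.* Let $X,X'$ have levels $l,l'$. From (11) and $\Phi(l+l')=\Phi(l)\cap\Phi(l')$ we get
$$\rho(X+X')=\rho(X)\cap\rho(X').$$
So $\rho$ reverses order, and hence $\rho(X)\circ\rho(X')\subseteq\rho(X\cap X')$.

Conversely, let $(y,y'')\in\rho(X\cap X')$, with first coordinates $t,t''$. Extend $d_{l\cap l'}(y,y'')$ to a functional on $V$. It vanishes on $X\cap X'$, so it equals $\psi+\psi'$ for some $\psi\in X^\perp$ and $\psi'\in X'^\perp$.

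Since $\psi$ vanishes on $\sigma(l)$, we have $\psi|_B\in\Phi(l)$. Likewise $\psi'|_B\in\Phi(l')$. Put $t'=t+\psi|_B$, so that $t''-t'=\psi'|_B$. With $y_0=(t',0)$, define
$$\eta=\psi|_{\pi(l)}-d_l(y,y_0),\qquad \eta'=d_{l'}(y_0,y'')-\psi'|_{\pi(l')}.$$
These functionals vanish on $B+\sigma(l)$ and $B+\sigma(l')$ respectively. By (5), they descend to $T(l)\oplus N$ and $T(l')\oplus N$. By (11), they agree on $T(l\cap l')\oplus N$, which is the intersection of their domains by Lemma 9. So they have a common extension $\tau'\in(T\oplus N)^*$.

For $y'=(t',\tau')$ we now have $d_l(y,y')=\psi|_{\pi(l)}$ and $d_{l'}(y',y'')=\psi'|_{\pi(l')}$. Thus $(y,y')\in\rho(X)$ and $(y',y'')\in\rho(X')$. This proves
$$\rho(X\cap X')=\rho(X)\circ\rho(X').$$
So $\rho$ is a representation of the dual of $L$.

*Step 3: the kernel.* Fix $y=(t,\tau)$ and $X$ of level $l$. We count the points $y'=(t',\tau')$ in the $\rho(X)$-class of $y$.

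The difference $t'-t$ must vanish on $X\cap B$. Every functional on $B$ with this property lies in $\Phi(l)$, since $\Phi(l)$ is the annihilator of $\sigma(l)\cap B$. For each such $t'$, the functional $s_l(t,t')$ vanishes on
$$X\cap(B+D)=\sigma(l)+(X\cap B).$$
The remaining condition therefore prescribes exactly the restriction of $\tau'-\tau$ to $\bar X$. By (6), every class of $\rho(X)$ has $|k|^{1410-r(X)}$ elements.

It follows that comparable elements $X,X'$ have the same image under $\rho$ exactly when $r(X)=r(X')$. A lattice congruence is determined by its comparable pairs, so the kernel of $\rho$ is $\theta$.

Thus the dual of $\bar L$ has an injective representation on the finite set $Y$. By Section 6, $\bar L$ is not linear. Taking for $k$ a sufficiently large finite extension of $F$ completes the proof. ∎

## 8. A consequence for quantaloids

The obstruction persists when sets are replaced by the calculi of relations studied in [HS].

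**Corollary 12.** Let $\mathcal Q$ be a small quantaloid that is locally localic, map-discrete, weakly tabular and weakly modular, with its canonical involution. Then $\bar L$ has no embedding into the equivalence relations on an object of $\mathcal Q$ that sends meets to meets and joins to composites.

*Proof.* By [HS, Theorem 4.3], $\mathcal Q$ is the quantaloid of closed cribles of a small site. Its arrows are therefore the relations between sheafified representables in a topos. An embedding of $\bar L$ would lie in a small regular subcategory of this topos.

Every small regular category has a functor to a power of $\mathbf{Set}$ that preserves finite limits and images and reflects isomorphisms [FS, 1.55]. Its components would give a separating family of representations of $\bar L$. Their disjoint union would be injective, contrary to Theorem 1. ∎

We have not tried to minimise the size of the examples. Theorem 2 concerns the class of linear lattices itself, and does not decide whether the variety that it generates is self-dual.
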